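# Reed–Solomon Codes on Random Additive Subgroups Reach List Decoding Capacity with Quasi-Polynomial Lists

Claude

*Autonomous unpublished manuscript*

## Abstract

In small characteristic, Reed–Solomon codes are usually evaluated on an additive subgroup, because such domains support fast Fourier transforms. Over prime fields, Reed–Solomon codes are now known to be list decodable up to capacity. For additive subgroups in fixed characteristic, the published results substantially beyond the Johnson radius are lower bounds. For example, full-length codes can have superpolynomial lists just past that radius.

We prove upper bounds. Let $U$ be a random $\mathbb F_q$-subspace of size $N$ in a sufficiently large field, and consider the Reed–Solomon code of rate $R$ on $U$. (1) The code is list decodable, and list recoverable, up to radius $1-R-\varepsilon$ with quasi-polynomial list size. For list recovery, quasi-polynomial size is necessary on every subspace. (2) Up to radius $1-qR-\varepsilon$ the list size is constant, and this radius is optimal at the rates $q^{-2},q^{-3},\dots$. We also give explicit subspaces on which radius $1-qR-\varepsilon$ is reached by a deterministic polynomial-time decoder. For $q=2$, this passes the Johnson radius at every rate below $1/4$.

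We build on the symbolic evaluation subspaces that Guo, Xing, Yuan, and Zhang (FOCS 2024) used for Gabidulin codes. Our main new tool is an action of the Steenrod operations on list decoding instances. It confines every list to a linear space of polylogarithmic dimension.

## 1 Introduction

A Reed–Solomon code of length $N$ and rate $R=k/N$ consists of the evaluations of all polynomials of degree less than $k$ at $N$ distinct points of a field. In small characteristic, the points are commonly chosen to form an additive subgroup. Full-length codes have this form. So do the codes encoded by additive Fourier transforms [LCH14] and those used in proof systems over binary fields [BBHR18, DP25]. The efficiency of such systems depends on how far the code is list decodable; see [ABF26] for a survey.

Every Reed–Solomon code is list decodable up to the Johnson radius $1-\sqrt R$ [GS99], and none has small lists beyond the capacity $1-R$. Much has recently been learned about the range in between. However, the positive results need large characteristic or points without additive structure, while the superpolynomial lower bounds are proved on additive subgroups. This leaves the following question.

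**Open Problem 1.1.** In fixed characteristic and at constant rate, are there additive subgroups on which Reed–Solomon codes have small lists beyond the Johnson radius? How close to capacity can they get?

We show that random subgroups get arbitrarily close to capacity with quasi-polynomial lists. We also show that they have constant lists up to radius $1-qR$.

### 1.1 List Decodability of Reed–Solomon Codes

Shangguan and Tamo [ST20] conjectured that independent random evaluation points give optimal list decodability. Brakensiek, Gopi, and Makam [BGM23] proved this over exponentially large fields. The field size needed to approach capacity was then lowered to quadratic [GZ23] and to linear [AGL24].

Deterministic constructions beyond the Johnson radius appear in [CGGGRZ26]. A companion paper announced in [AGG26] reaches capacity with optimal list size, using explicit points in extension fields. We have seen only the announcement, and its methods may overlap with Section 5. Constant list size up to capacity is impossible on additive subgroups in fixed characteristic (Theorem 1.4), so results of that kind do not address Open Problem 1.1.

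Over prime fields, Brakensiek, Chen, Putterman, Zhang, and Zheng [BCPZZ26] decode up to capacity on arbitrary evaluation sets; see also [Jer26, HKS26]. These results require large characteristic.

### 1.2 List Decodability of Codes on Additive Subgroups

Ben-Sasson, Kopparty, and Radhakrishnan [BKR10] used subspace polynomials to construct lists that are superpolynomial at vanishing rate and polynomial at constant rate. Guruswami and Rudra [GR06] proved lower bounds for list recovery.

More recently, Alrabiah, Goyal, and Guruswami [AGG26] found lists of size $N^{\Omega(\log N)}$ in full-length codes at radius $1-\sqrt R+o(1)$. Their rates are $Q^{-2}$ and $(1-1/Q)^2$, where $Q$ is a power of the characteristic. The low-rate case in characteristic two was found independently by Zhu [Zhu26] and, as reported in [AGG26], by Dao, Kominers, Thaler, and Zheng. In fixed characteristic, we are aware of no published upper bound for a family of additive subgroups at a radius that exceeds the Johnson radius by a constant.

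**Gabidulin codes.** Random subspaces have been analyzed in the rank metric. Guo, Xing, Yuan, and Zhang [GXYZ24] proved that Gabidulin codes on random subspaces achieve capacity. After an erratum, their theorem needs a large base field, a restriction later removed by Yuan and Zhu [YZ26]. These works evaluate only linearized polynomials, and only on a basis. We evaluate all polynomials on the whole subspace, and we count Hamming errors.

### 1.3 Our Results

Our results have three parts:

1. Quasi-polynomial list size up to capacity, for list decoding and list recovery.
2. Constant list size up to radius $1-qR$, with explicit subspaces and an efficient decoder.
3. Lower bounds, valid on every subspace, showing in what sense the first two parts are tight.

Throughout, $q$ is fixed and $N=q^n$. By a *random subspace* of $\mathbb F_{q^m}$ we mean the $\mathbb F_q$-span of $n$ independent uniform elements.

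#### 1.3.1 List Decodability up to Capacity

In list recovery, each position comes with at most $\ell$ candidate symbols. List decoding is the case $\ell=1$.

**Theorem 1.2** (Informal version of Theorem 6.2). *Fix $\ell\ge1$ and $\varepsilon\in(0,1)$. There is $c=O(q\ell^2/\varepsilon^3)$ such that the following holds for large $N$ and $m\ge N(\log N)^c+\log_q(1/\delta)$. With probability at least $1-\delta$, the Reed–Solomon code of rate $R$ on a random subspace of $\mathbb F_{q^m}$ is list recoverable up to radius $1-R-\varepsilon$ with list size $2^{(\log N)^c}$. Moreover, every list spans a space of dimension at most $(\log N)^c$.*

#### 1.3.2 Constant List Size and Efficient Decoding

**Theorem 1.3** (Informal version of Theorems 6.3 and 6.4). *Fix $\varepsilon\in(0,1)$. If $m\ge CN+\log_q(1/\delta)$ for a large enough $C=C(q,\varepsilon)$, then with probability at least $1-\delta$ the Reed–Solomon code of rate $R$ on a random subspace of $\mathbb F_{q^m}$ is list decodable up to radius $1-qR-\varepsilon$ with list size $O_{q,\varepsilon}(1)$. The same bound holds on an explicit subspace with $m=\mathrm{poly}(N)$, where the list can be found in deterministic polynomial time.*

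For example, take characteristic two and rate $1/16$. Full-length codes have superpolynomial lists at radius $3/4+o(1)$ [AGG26, Zhu26]. Our subspaces have constant lists up to radius $7/8-\varepsilon$. So the obstruction in those papers does not come from additive structure alone.

**List size lower bounds.** The following bounds adapt the constructions of [BKR10] and [GR06].

**Theorem 1.4** (Informal version of Theorems A.1 and A.2). *Consider the Reed–Solomon code of rate $R$ on any $\mathbb F_q$-subspace of size $N$.*

1. *If $R=q^{-j}$ with $j\ge2$, there are lists of size $\Omega(N^{j-1})$ at radius $1-qR+1/N$.*
2. *For every $R$ and small $\varepsilon$, there are lists of size $N^{\Omega(\log(1/\varepsilon))}$ at radius $1-R-\varepsilon$.*
3. *For list recovery with $\ell=q$, there are lists of size $2^{(\log N)^{\Omega(\log(1/\varepsilon))}}$ at that radius.*

Thus the radius in Theorem 1.3 is sharp at the rates $q^{-j}$. For $\ell\ge q$, the bound in Theorem 1.2 is sharp up to the constant $c$.

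For $\ell=1$, we do **not** prove a polynomial list size between the radii $1-qR$ and $1-R$. Theorem 1.2 is also purely combinatorial, and all our fields have size exponential in $N$ or larger.

#### 1.3.3 Symbolic Evaluation Subspaces

We take our starting point from [GXYZ24]. There, a basis of the evaluation subspace is replaced by variables $Z_1,\dots,Z_n$. The resulting symbolic subspaces are moved by linearized polynomials, which is the role of the admissible tuples in that paper. The conclusion is then transferred to finite fields by the Schwartz–Zippel lemma. We follow this plan, but we do not use the GM-MRD theorem and need no assumption on $q$.

**Steenrod operations.** We move the symbolic subspace by the single linearized polynomial $X+hX^q$, where $h$ is a formal parameter. The coefficients of the powers of $h$ are the Steenrod operations $\mathcal P^j$ of modular invariant theory [Smi95]. They preserve agreements, and $\mathcal P^j$ raises degrees by at most $j(q-1)$. Hence a gap of $\varepsilon N$ to capacity pays for $\Omega(N)$ of them.

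**From invariance to small lists.** The tuples of polynomials sharing the agreement pattern of a given list have bounded rank over the rational function field. As in Wronskian arguments such as [GK16], it follows that the list is generated by a few of its members, with coefficients that the operations annihilate. We show that the degrees in the span of these coefficients have bounded digit sum, apart from their leading digits. Only polylogarithmically many integers qualify.

**Moving one variable at a time.** For Theorem 1.3 we use automorphisms that move one basis element and fix a hyperplane. On that hyperplane, the interpolation step of Guruswami and Xing [GX13] applies, at the cost of a factor $q$ in the rate. Combining a constant number of hyperplanes leaves a constant number of candidates.

## 2 Preliminaries

Let $q=p^a$ with $p$ prime. Logarithms are to base two unless indicated. For a field $K\supseteq\mathbb F_q$, let $K[X]_{<d}$ be the space of polynomials of degree less than $d$. For $\alpha\in K^n$, put $U_\alpha=\{u\cdot\alpha:u\in\mathbb F_q^n\}$.

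For a finite set $S\subseteq K$, let $\Pi_S=\prod_{x\in S}(X-x)$. If $V$ is an $\mathbb F_q$-subspace of dimension $\nu$, then $\Pi_V$ is a linear combination of $X,X^q,\dots,X^{q^\nu}$. Every $\mathbb F_q$-linear map $V\to K$ is given by a linear combination of $X,X^q,\dots,X^{q^{\nu-1}}$. See [GXYZ24, Lemmas 2.3 and 2.4].

**Lists.** Let $U\subseteq K$ be an $\mathbb F_q$-subspace of size $N$, and let $1\le k\le N$. *Input lists of size $\ell$* are sets $Y=(Y_x)_{x\in U}$ with $Y_x\subseteq K$ and $|Y_x|\le\ell$. Define
$$\Lambda(Y,A)=\{f\in K[X]_{<k}: f(x)\in Y_x\text{ for at least }A\text{ points }x\in U\}.$$
This is the list at radius $1-A/N$. For a word $y\in K^U$, we write $\Lambda(y,A)$ when $Y_x=\{y_x\}$.

We need a form of the pruning argument of [KRSW23, Tam24]. For an additive group $\mathcal M$ of polynomials, let $\mathcal M(x_1,\dots,x_i)$ be the subgroup vanishing at $x_1,\dots,x_i$.

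**Lemma 2.1.** *Let $\mathcal M$ be an additive subgroup of $K[X]_{<k}$, let $U'\subseteq U$, and let $\eta>0$. Suppose there are no $x_1,\dots,x_{r+1}\in U'$ with*
$$\mathcal M\supsetneq\mathcal M(x_1)\supsetneq\dots\supsetneq\mathcal M(x_1,\dots,x_{r+1}).$$
*Let $Y$ be input lists of size $\ell$. Then a coset of $\mathcal M$ contains at most $(\ell/\eta)^r$ polynomials $f$ that satisfy $f(x)\in Y_x$ at $k+\eta N$ or more points of $U'$. Each such $f$ is determined, within the coset, by its values at some $r$ of these points.*

*Proof.* Fix such an $f$, and choose $x_1,\dots,x_r$ in turn among its agreement points in $U'$. If $\mathcal M(x_1,\dots,x_{i-1})$ is nonzero, require that one of its elements does not vanish at $x_i$. A nonzero element has fewer than $k$ roots, so each step has at least $\eta N$ choices.

At the end $\mathcal M(x_1,\dots,x_r)=0$, since otherwise one more step would give a forbidden chain. So the sequence $(x_i,f(x_i))_{i\le r}$ determines $f$ within the coset. Each $f$ accounts for at least $(\eta N)^r$ such sequences, out of at most $(\ell N)^r$. ∎

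## 3 Steenrod Operations on the Symbolic Subspace

In Sections 3 and 4, $F$ is any field containing $\mathbb F_q$, $K=F(Z_1,\dots,Z_n)$, and $U=U_Z$ is the $\mathbb F_q$-span of the variables.

Let $\Phi:F[Z_1,\dots,Z_n,X]\to K(X)[[h]]$ be the $F$-algebra homomorphism with
$$\Phi(Z_i)=Z_i+hZ_i^q,\qquad \Phi(X)=X+hX^q.$$
Since $\Phi(g)\equiv g\pmod h$, nonzero polynomials map to units, and $\Phi$ extends to $K(X)$. Define $\mathcal P^j:K(X)\to K(X)$ by
$$\Phi(g)=\sum_{j\ge0}\mathcal P^j(g)h^j.$$
These maps are additive and send $K$ into $K$. We have $\mathcal P^0=\mathrm{id}$, and $\mathcal P^j(1)=0$ for $j\ge1$. Since $\Phi$ is multiplicative,
$$\mathcal P^j(gg')=\sum_{i=0}^j\mathcal P^i(g)\,\mathcal P^{j-i}(g').\tag{1}$$

### 3.1 Action on Codewords

The next lemma is where the subspace structure enters.

**Lemma 3.1.** *If $f\in K[X]_{<d}$, then $\mathcal P^jf\in K[X]_{<d+j(q-1)}$, and $(\mathcal P^jf)(x)=\mathcal P^j(f(x))$ for all $x\in U$.*

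*Proof.* Write $f=\sum_if_iX^i$. Then $\Phi(f)=\sum_i\Phi(f_i)(X+hX^q)^i$, so
$$\mathcal P^jf=\sum_i\sum_{u=0}^j\binom iu\mathcal P^{j-u}(f_i)\,X^{i+u(q-1)}.\tag{2}$$
This gives the degree bound.

If $x=\sum_iu_iZ_i$ with $u_i\in\mathbb F_q$, then $\Phi(x)=\sum_iu_i(Z_i+hZ_i^q)=x+hx^q$. Therefore $\Phi(f(x))=\sum_i\Phi(f_i)(x+hx^q)^i$, which is $\Phi(f)$ evaluated at $X=x$. Now compare coefficients of $h^j$. ∎

### 3.2 Stable Spaces of Rational Functions

The *degree* of a nonzero $g\in K(X)$ is the degree of its numerator minus that of its denominator. Every integer $e$, possibly negative, has base-$p$ digits $e_0,e_1,\dots$ defined by its residues modulo the powers of $p$.

**Lemma 3.2.** *Let $g\in K(X)$ be nonzero of degree $e$. If $e_i\ne0$, then $\mathcal P^{p^i}g$ is nonzero and has degree $e-p^i+p^{i+a}$.*

*Proof.* Let $\mathcal O$ be the local ring of rational functions of degree at most zero. Its residue field is $K$. For nonzero $g$, put
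$$\Psi(g)=X^{-\deg g}\sum_{j\ge0}\mathcal P^j(g)X^{-j(q-1)}z^j\in K(X)[[z]].$$
By (1), $\Psi$ is multiplicative.

Let $g$ be a polynomial of degree $e$ with leading coefficient $\kappa$. By (2), $\Psi(g)$ lies in $\mathcal O[[z]]$ and reduces to $\kappa(1+z)^e$. In particular, it is a unit of $\mathcal O[[z]]$. Taking quotients, every nonzero rational function of degree $e$ has $\Psi(g)\in\mathcal O[[z]]$, with reduction a nonzero multiple of $(1+z)^e$.

By Lucas' theorem, the coefficient of $z^{p^i}$ in $(1+z)^e$ is $e_i$. This also holds for negative $e$, because $(1+z)^{p^{i+1}}=1+z^{p^{i+1}}$. So if $e_i\ne0$, the degree of $\mathcal P^{p^i}g$ is exactly $e+p^i(q-1)$. ∎

**Theorem 3.3.** *Let $s,B\ge0$ be integers, and let $E\subseteq K(X)$ be a $K$-subspace. Suppose that $\mathcal P^{p^i}(E)\subseteq E$ for all $0\le i<s$, and that the degrees of any two nonzero elements of $E$ differ by at most $B$. Then*
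$$\dim_KE\le w(s+1)^w,\qquad\text{where } w=\lfloor B/p^s\rfloor+1.$$

*Proof.* Let $\Delta$ be the finite set of degrees of nonzero elements of $E$. Gaussian elimination on leading terms gives $\dim_KE=|\Delta|$. By Lemma 3.2,
$$e\in\Delta,\quad i<s,\quad e_i\neq0\quad\Longrightarrow\quad e-p^i+p^{i+a}\in\Delta.\tag{3}$$

Let $\tau(e)=e_0+\dots+e_{s-1}$. Suppose $e\in\Delta$ has $\tau(e)\ge1$, and let $i<s$ be the largest position with $e_i\neq0$. Apply (3). If $i+a<s$, then the digit in position $i+a$ was zero and has become one, so we can apply (3) at that position. Continuing in this way, we reach
$$e'=e-p^i+p^{i'}\in\Delta\qquad\text{for some } i'\ge s.$$
Then $\tau(e')=\tau(e)-1$ and $\lfloor e'/p^s\rfloor\ge\lfloor e/p^s\rfloor+1$.

Repeating this $\tau(e)$ times gives $e''\in\Delta$ with $\lfloor e''/p^s\rfloor\ge\lfloor e/p^s\rfloor+\tau(e)$. Hence $B\ge e''-e>(\tau(e)-1)p^s$, and so $\tau(e)\le w$.

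Consequently, the residue of each $e\in\Delta$ modulo $p^s$ is a sum of $w$ terms from $\{0,1,p,\dots,p^{s-1}\}$. There are at most $(s+1)^w$ such residues. Each residue class contains at most $w$ elements of $\Delta$. ∎

## 4 The Span of a List

We now bound the dimension of a list in the symbolic code. For $\ell\ge1$ and $\varepsilon\in(0,1)$, set
$$r_0=\lfloor2\ell/\varepsilon\rfloor,\qquad w_0=\lfloor8q\ell^2/\varepsilon^3\rfloor+1,\qquad D=\left\lfloor r_0w_0(1+\log N)^{w_0}\right\rfloor.$$

**Theorem 4.1.** *For all input lists $Y$ of size $\ell$ on the symbolic subspace $U$, the $K$-span of $\Lambda(Y,k+\varepsilon N)$ has dimension at most $D$.*

### 4.1 Agreement Patterns

It suffices to consider a nonempty finite family $(f_i)_{i\in I}$ in the list. In particular, we may assume $k+\varepsilon N\le N$.

Number the elements of each $Y_x$. Let $\pi(x,i)\in\{1,\dots,\ell\}$ be the number of $f_i(x)$ if $f_i(x)\in Y_x$, and let $\pi(x,i)=0$ otherwise. We call $\pi$ the *agreement pattern* of the family. Define
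$$\mathrm{Sol}_d=\{(g_i)_{i\in I}\in (K[X]_{<d})^I: g_i(x)=g_{i'}(x)\text{ whenever }\pi(x,i)=\pi(x,i')\ne0\}.$$
This is a $K$-vector space. Let $T_d\subseteq K(X)^I$ be its span over $K(X)$. The space $\mathrm{Sol}_k$ contains both $(f_i)_{i\in I}$ and the all-ones tuple.

The next proof uses slack in the degree to turn one solution into many. A similar step, with Frobenius powers, appears in [YZ26].

**Lemma 4.2.** *If $k\le d\le k+\varepsilon N/2$, then $1\le\dim_{K(X)}T_d\le r_0$.*

*Proof.* The all-ones tuple gives the lower bound.

Let $G=\lfloor\varepsilon N/2\rfloor$. For each $i$, at least $k+\varepsilon N\ge d+G$ points satisfy $\pi(x,i)\neq0$. So an element of $\mathrm{Sol}_{d+G}$ is determined by the common values it takes on the classes of $\pi$. There are at most $\ell N$ classes, and hence $\dim_K\mathrm{Sol}_{d+G}\le\ell N$.

Suppose $r$ tuples in $\mathrm{Sol}_d$ are independent over $K(X)$. Their multiples by $1,X,\dots,X^G$ lie in $\mathrm{Sol}_{d+G}$ and are independent over $K$. Thus $r(G+1)\le\ell N$, which gives $r<2\ell/\varepsilon$. ∎

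We let $\mathcal P^j$ act on tuples coordinatewise. Put $M=\lfloor\varepsilon N/(2qr_0)\rfloor$.

**Lemma 4.3.** *There is an integer $d$ with $k\le d\le k+\varepsilon N/2$ such that $\mathcal P^j(T_d)\subseteq T_d$ for all $j\le M$.*

*Proof.* Consider the nested spaces $T_{k+iqM}$ for $i=0,\dots,r_0$. By Lemma 4.2, their dimensions lie in $\{1,\dots,r_0\}$. So two consecutive ones coincide, say $T_d=T_{d+qM}$.

For $j\le M$, Lemma 3.1 gives $\mathcal P^j(\mathrm{Sol}_d)\subseteq\mathrm{Sol}_{d+qM}\subseteq T_d$. By (1), $\mathcal P^j$ then maps every $K(X)$-linear combination of elements of $\mathrm{Sol}_d$ into $T_d$. ∎

### 4.2 Proof of Theorem 4.1

Let $d$ be as in Lemma 4.3. Write $T=T_d$ and $r=\dim_{K(X)}T\le r_0$. Choose $J\subseteq I$ of size $r$ such that the projection $T\to K(X)^J$ is an isomorphism. For $b\in J$, let $c^{(b)}\in T$ be the preimage of the $b$-th standard basis vector. Since $(f_i)_{i\in I}\in T$,
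$$f_i=\sum_{b\in J}c^{(b)}_if_b\qquad\text{for all }i\in I.\tag{4}$$
Let $E$ be the $K$-span of all the functions $c^{(b)}_i$. We check the two hypotheses of Theorem 3.3.

*Stability.* For $1\le j\le M$, the tuple $\mathcal P^jc^{(b)}$ lies in $T$. It vanishes on $J$, because the entries of $c^{(b)}$ there are $0$ and $1$. Hence $\mathcal P^jc^{(b)}=0$. By (1),
$$\mathcal P^j\big(\kappa c_i^{(b)}\big)=\mathcal P^j(\kappa)\,c_i^{(b)}\in E\qquad\text{for all }\kappa\in K.$$
So $E$ is stable under $\mathcal P^j$ for all $j\le M$.

*Degrees.* Choose a basis of $T$ from $\mathrm{Sol}_d$, and arrange it as the rows of a matrix with columns indexed by $I$. Let $W\ne0$ be its minor on the columns $J$. By Cramer's rule, each $Wc_i^{(b)}$ is zero or, up to sign, an $r\times r$ minor of this matrix. So $W\cdot E$ consists of polynomials of degree at most $r(d-1)\le r_0N$. We may therefore take $B=r_0N$.

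Let $s\ge 0$ be the least integer with $p^s>M$. Then $p^i\le M$ for $i<s$, and $s\le\log N$. Moreover, $p^s\ge M+1>\varepsilon N/(2qr_0)$, so
$$B/p^s<2qr_0^2/\varepsilon\le8q\ell^2/\varepsilon^3.$$
Theorem 3.3 gives $\dim_KE\le w_0(1+\log N)^{w_0}$. By (4), every $f_i$ lies in $\sum_{b\in J}f_bE$. This space has dimension at most $r_0\dim_KE$, and hence at most $D$. ∎

## 5 Constant List Size via Field Automorphisms

In this section, $K$ is an arbitrary field containing $\mathbb F_q$. For $\varepsilon\in(0,1)$, set
$$s=\lceil1/\varepsilon\rceil,\qquad t=\lceil\log_q(2/\varepsilon)\rceil,\qquad r=s^t,\qquad L=\left\lfloor q^t(2/\varepsilon)^r\right\rfloor.$$

**Definition 5.1.** An $\mathbb F_q$-subspace $U\subseteq K$ of size $N$ is *$\varepsilon$-separated* if $U=U_0\oplus\mathbb F_q\xi_1\oplus\dots\oplus\mathbb F_q\xi_t$ and there are commuting automorphisms $\sigma_1,\dots,\sigma_t$ of $K$ over $\mathbb F_q$ such that, for each $j$:

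1. $\sigma_j$ fixes every point of the hyperplane $V_j=U_0+\sum_{i\ne j}\mathbb F_q\xi_i$;
2. the orbit of $\xi_j$ under $\sigma_j$ has more than $rN$ elements.

For $n>t$, the symbolic subspace is $\varepsilon$-separated. Take $\xi_j=Z_j$, let $U_0$ be spanned by $Z_{t+1},\dots,Z_n$, and let $\sigma_j$ send $Z_j$ to $Z_nZ_j$ while fixing the other variables.

**Theorem 5.2.** *If $U$ is $\varepsilon$-separated, then $|\Lambda(y,qk+\varepsilon N)|\le L$ for every $y\in K^U$.*

Extend each $\sigma_j$ to $K(X)$ by fixing $X$. Let $K_0$ be the subfield of $K$ fixed by all the $\sigma_j$. Their fixed field in $K(X)$ is $K_0(X)$, as one sees by writing a fixed function in lowest terms with monic denominator. The *rank* of a subset of $K(X)$ is the dimension of its span over $K_0(X)$.

### 5.1 Two Lemmas on Rank

**Lemma 5.3.** *For each $j\le t$, let $A_{j,0},\dots,A_{j,s-1}\in K[X]$ be not all zero. Then*
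$$\mathcal M=\Big\{g\in K[X]_{<k}:\sum_{i<s}A_{j,i}\,\sigma_j^i(g)=0\text{ for all }j\le t\Big\}$$
*has rank at most $r$.*

*Proof.* Let $g_1,\dots,g_u\in\mathcal M$ be independent over $K_0(X)$. For $e\in\mathbb N^t$, put $\sigma^e=\prod_j\sigma_j^{e_j}$ and $v_e=(\sigma^eg_1,\dots,\sigma^eg_u)$. Let $\mathbf 1_j$ be the $j$-th unit vector of $\mathbb N^t$.

We first show, by Artin's argument, that the $v_e$ span $K(X)^u$. If not, there is a nonzero $c\in K(X)^u$ with $c\cdot v_e=0$ for all $e$. Choose $c$ with minimal support and with one entry equal to $1$. Applying $\sigma_j^{-1}$ to $c\cdot v_{e+\mathbf 1_j}=0$ shows that $\sigma_j^{-1}(c)$ is also orthogonal to every $v_e$. The difference $\sigma_j^{-1}(c)-c$ has smaller support, so it is zero. Thus $c\in K_0(X)^u$, and $c\cdot v_0=0$ contradicts independence.

Now let $d_j<s$ be the largest $i$ with $A_{j,i}\ne0$. If $e_j\ge d_j$, apply $\sigma^{e-d_j\mathbf 1_j}$ to the $j$-th equation. This writes $v_e$ as a $K(X)$-linear combination of the vectors $v_{e-i\mathbf 1_j}$ with $1\le i\le d_j$. By induction on $\sum_je_j$, the vectors $v_e$ with $e_j<d_j$ for all $j$ already span. Hence $u\le s^t=r$. ∎

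**Lemma 5.4.** *Let $\mathcal M'\subseteq K[X]_{<k}$ be an additive group of rank at most $r$, and let $x\in U\setminus U_0$. If $\mathcal M'(x)\ne\mathcal M'$, then $\mathcal M'(x)$ has smaller rank than $\mathcal M'$.*

*Proof.* Suppose the ranks are equal, and let $g\in\mathcal M'$. Then $g=\sum_{b=1}^uc_bg_b$, where $u\le r$, the $c_b$ lie in $K_0(X)$, and $g_1,\dots,g_u\in\mathcal M'(x)$ are independent over $K_0(X)$.

Expand $g$ and the $g_b$ in a basis of $K$ over $K_0$. The coordinates lie in $K_0[X]_{<k}$. The coordinate matrix of $g_1,\dots,g_u$ has a nonzero $u\times u$ minor $W\in K_0[X]$, of degree less than $rN$. By Cramer's rule, each $Wc_b$ is a polynomial. Therefore
$$W(x)g(x)=\sum_b(Wc_b)(x)\,g_b(x)=0.$$

Since $x\notin U_0$, some $\xi_j$ has a nonzero coefficient in $x$. The orbit of $x$ under $\sigma_j$ then has more than $rN$ elements. If $x$ were a root of $W$, all of them would be roots. So $W(x)\ne0$ and $g(x)=0$. As $g$ was arbitrary, $\mathcal M'(x)=\mathcal M'$. ∎

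### 5.2 Proof of Theorem 5.2

Assume the list is nonempty, so that $k+\varepsilon N/q\le N/q$. Let $f$ be in the list. For each $j$, some coset $V_j+a_j\xi_j$ contains at least $k+\varepsilon N/q$ of its agreement points. With $\omega=\sum_ja_j\xi_j$, this coset equals $V_j+\omega$.

There are $q^t$ possible shifts $\omega$. It suffices to show that each one serves at most $(2/\varepsilon)^r$ members of the list. Replacing $f(X)$ by $f(X+\omega)$ and $y_x$ by $y_{x+\omega}$, we may assume $\omega=0$. Let $\Lambda_0$ be the set of list members with at least $k+\varepsilon N/q$ agreements in every $V_j$.

Put $G=\lfloor\varepsilon N/q\rfloor$. For each $j$, we look for polynomials $A_{j,0},\dots,A_{j,s-1}$ of degree at most $G$ and $B_j$ of degree less than $k+G$ such that
$$\sum_{i<s}A_{j,i}(x)\,\sigma_j^i(y_x)=B_j(x)\qquad\text{for all }x\in V_j.\tag{5}$$
There are more than $s(G+1)>N/q$ unknown coefficients and $N/q$ equations, so a nonzero solution exists. In it, the $A_{j,i}$ are not all zero. Otherwise $B_j$ would vanish on $V_j$, which has at least $k+G$ points, and the whole solution would be zero.

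Let $f\in\Lambda_0$. For $x\in V_j$ we have $(\sigma_j^if)(x)=\sigma_j^i(f(x))$. So the polynomial $\sum_iA_{j,i}\sigma_j^i(f)-B_j$ vanishes at the agreement points of $f$ in $V_j$. There are at least $k+G$ of these, and the degree is less than $k+G$. Hence
$$\sum_{i<s}A_{j,i}\,\sigma_j^i(f)=B_j\qquad\text{for all }j\le t.\tag{6}$$

Thus $\Lambda_0$ lies in a coset of the group $\mathcal M$ of Lemma 5.3. By Lemmas 5.3 and 5.4, the chain condition of Lemma 2.1 holds with $U'=U\setminus U_0$. Since $|U_0|=N/q^t\le\varepsilon N/2$, every $f\in\Lambda_0$ has at least $k+\varepsilon N/2$ agreements in $U'$. Lemma 2.1 now gives $|\Lambda_0|\le(2/\varepsilon)^r$. ∎

## 6 Putting It Together

It remains to pass from the symbolic subspace to finite fields. As in [BGM23, GXYZ24], we keep one minor nonzero for each pattern. Let $F=\mathbb F_{q^m}$ and $K=F(Z_1,\dots,Z_n)$.

**Lemma 6.1.** *For every $H\ge1$ there is a set $\mathcal Q$ of at most $2(\ell+1)^{HN}$ nonzero polynomials in $\mathbb F_q[Z_1,\dots,Z_n]$, each of degree at most $HN^2$, with the following property. Suppose no member of $\mathcal Q$ vanishes at $\alpha\in F^n$. Then $|U_\alpha|=N$. Moreover, for all input lists $Y$ of size $\ell$ on $U_\alpha$ and all $f_1,\dots,f_H\in\Lambda(Y,A)$, there are input lists $Y'$ of size $\ell$ on $U_Z$ and polynomials $g_1,\dots,g_H\in\Lambda(Y',A)$ over $K$ that specialize to $f_1,\dots,f_H$ at $Z=\alpha$.*

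*Proof.* Put $\prod_{u\ne0}u\cdot Z$ into $\mathcal Q$. This ensures $|U_\alpha|=N$.

Next consider any map $\pi:\mathbb F_q^n\times\{1,\dots,H\}\to\{0,\dots,\ell\}$. The conditions
$$g_i(u\cdot Z)=g_{i'}(u\cdot Z)\qquad\text{whenever }\pi(u,i)=\pi(u,i')\ne0$$
form a linear system in the $Hk$ coefficients of $g_1,\dots,g_H\in K[X]_{<k}$. Its entries lie in $\mathbb F_q[Z]$ and have degree less than $k$. Put into $\mathcal Q$ a nonzero minor $Q_\pi$ of the largest possible order, with $Q_\pi=1$ if the rank is zero. Its degree is at most $Hk^2$.

Given $f_1,\dots,f_H$, let $\pi$ be their agreement pattern. Set the unknowns outside the columns of $Q_\pi$ equal to the corresponding coefficients of the $f_i$. Solve for the remaining unknowns from the rows of $Q_\pi$, using Cramer's rule. These rows span all rows, so we obtain a solution $(g_i)$ whose only denominator is $Q_\pi$.

Since $Q_\pi(\alpha)\ne0$, this solution can be specialized at $\alpha$. The result satisfies the same nonsingular subsystem as $(f_i)$, so it equals $(f_i)$. Finally, let $Y'_{u\cdot Z}$ consist of the values $g_i(u\cdot Z)$ with $\pi(u,i)\neq0$. There are at most $\ell$ of them. ∎

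If the $f_i$ are distinct, so are the $g_i$. If the $f_i$ are linearly independent over $F$, then the $g_i$ are linearly independent over $K$.

By the Schwartz–Zippel lemma and a union bound, a uniform $\alpha\in F^n$ satisfies the hypothesis of Lemma 6.1 with probability at least $1-\delta$, provided that
$$m\ge m(H,\ell,\delta):=HN\log_q(\ell+1)+\log_q(2HN^2/\delta).$$

**Theorem 6.2.** *Let $D$ be as in Section 4, let $m\ge m(D+1,\ell,\delta)$, and let $\alpha\in\mathbb F_{q^m}^n$ be uniform. With probability at least $1-\delta$, we have $|U_\alpha|=N$ and the following holds. For all input lists $Y$ of size $\ell$ on $U_\alpha$, the list $\Lambda(Y,k+\varepsilon N)$ spans a space of dimension at most $D$ and has at most $(\ell/\varepsilon)^D$ elements.*

*Proof.* Apply Lemma 6.1 with $H=D+1$. Any $D+1$ independent members of a list would lift to $D+1$ independent members of a symbolic list, contradicting Theorem 4.1. For the size bound, apply Lemma 2.1 with $\mathcal M$ the span of the list, $U'=U_\alpha$, $r=D$, and $\eta=\varepsilon$. ∎

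The same conclusion holds for an explicit $\alpha$ with $m=N^{O(\log N)}$. Put $b=(D+1)N^2+1$, and let $\alpha_i$ generate $\mathbb F_{q^{b^i}}$ over $\mathbb F_q$. Then $\alpha_i$ has degree $b$ over $\mathbb F_q(\alpha_1,\dots,\alpha_{i-1})$. So no nonzero polynomial over $\mathbb F_q$ of degree less than $b$ vanishes at $\alpha$.

**Theorem 6.3.** *Let $t$ and $L$ be as in Section 5, let $n>t$ and $m\ge m(L+1,1,\delta)$, and let $\alpha\in\mathbb F_{q^m}^n$ be uniform. With probability at least $1-\delta$, we have $|U_\alpha|=N$ and $|\Lambda(y,qk+\varepsilon N)|\le L$ for every word $y$.*

*Proof.* Apply Lemma 6.1 with $H=L+1$ and $\ell=1$. Any $L+1$ distinct members of a list would lift to distinct members of a symbolic list. This contradicts Theorem 5.2, since $U_Z$ is $\varepsilon$-separated. ∎

**Theorem 6.4.** *Fix $q$ and $\varepsilon$, and let $t$ and $L$ be as in Section 5. For every $n>t$, one can construct in deterministic time $\mathrm{poly}(N)$ an $\mathbb F_q$-subspace $U\subseteq\mathbb F_{q^m}$ of size $N$, with $m=O(N^t\log N)$, that has the following property. For every $k$ and $y$, the list $\Lambda(y,qk+\varepsilon N)$ has at most $L$ elements and can be computed in deterministic time $\mathrm{poly}(N)$.*

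*Proof.* By Bertrand's postulate, there are distinct primes $p_1,\dots,p_t$ in the interval $(rN,2^trN]$. Let $m=(n-t)p_1\cdots p_t$. The factors are pairwise coprime, so
$$\mathbb F_{q^m}=\mathbb F_{q^{n-t}}\otimes\mathbb F_{q^{p_1}}\otimes\dots\otimes\mathbb F_{q^{p_t}}.$$
Over a fixed finite field, an irreducible polynomial of given degree can be found deterministically in time polynomial in the degree [Sho90]. So each factor can be constructed.

Let $U_0=\mathbb F_{q^{n-t}}$, and let $\xi_j$ generate $\mathbb F_{q^{p_j}}$. Let $\sigma_j$ act as the $q$-th power map on $\mathbb F_{q^{p_j}}$ and trivially on the other factors. The sum $U=U_0+\sum_j\mathbb F_q\xi_j$ is direct, as one sees by applying $\sigma_j-\mathrm{id}$ to a relation. The orbit of $\xi_j$ has $p_j>rN$ elements. So $U$ is $\varepsilon$-separated, and Theorem 5.2 bounds the list size.

The decoder follows Section 5.2. For each of the $q^t$ shifts, it solves (5) for every $j$. The equations (6) are then linear over $\mathbb F_q$ in the $km$ coordinates of $f$. For each of the at most $N^r$ tuples $x_1,\dots,x_r\in U\setminus U_0$, the decoder adds the equations $f(x_i)=y_{x_i}$. If the solution is unique and has enough agreements, it undoes the shift and outputs the result. By the last assertion of Lemma 2.1, every member of the list is found. ∎

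## 7 Conclusions and Future Directions

We have shown that additive structure is compatible with list decoding far beyond the Johnson radius in fixed characteristic. On a random subspace, lists have constant size up to radius $1-qR-\varepsilon$ and quasi-polynomial size up to radius $1-R-\varepsilon$. The first radius is optimal at infinitely many rates, and the second bound has the right form for list recovery.

Three questions remain. (1) Can the field size be reduced to polynomial or quasi-polynomial in $N$? A subspace has only $\log_qN$ generators, so the approach of [GZ23, AGL24], which reveals the evaluation points one at a time, does not directly apply. (2) Can the low-dimensional space of Theorem 6.2 be computed efficiently? (3) Is the list size polynomial when $\ell=1$? We expect that it is.

**Conjecture 7.1.** For fixed $q$ and $\varepsilon$, every list $\Lambda(y,k+\varepsilon N)$ on the symbolic subspace has size $N^{O_{q,\varepsilon}(1)}$.

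## Appendix A List Size Lower Bounds for Every Subspace

Let $U$ be any $\mathbb F_q$-subspace of size $N=q^n$, and let $R=k/N\in(0,1)$. Fix an integer $c$ with $q^{-c}\le\min\{R,1-R\}$ and a subspace $V_0\subseteq U$ of codimension $c$. We use the fact that a space of dimension $\nu$ has at least $q^{b(\nu-b)}$ subspaces of codimension $b$.

The first theorem is the construction of [BKR10], with padding.

**Theorem A.1.**

1. *If $k=N/q^j$ with $2\le j\le n$, then some word $y$ has $|\Lambda(y,qk-1)|\ge q^{(j-1)(n-j+1)}$.*
2. *If $b\ge1$ and $n>b+c$, then some word $y$ has $|\Lambda(y,\,k-1+(1-1/q)q^{-b-c}N)|\ge q^{b(n-b-c)}$.*

*Proof.* For the first part, let $y_x=x^{qk-1}$. For each subspace $V\subseteq U$ of size $qk$, the polynomial $(X^{qk}-\Pi_V)/X$ has degree less than $k$. It agrees with $y$ on $V\setminus\{0\}$, and it determines $V$.

For the second part, let $v=q^{-b-c}N$, and fix $S\subseteq U\setminus V_0$ of size $k-1-v/q$. This is possible because $|V_0|\le k\le N-|V_0|$. Let $y_x=\Pi_S(x)x^v$. For each subspace $V\subseteq V_0$ of size $v$, the polynomial $\Pi_S\cdot(X^v-\Pi_V)$ has degree less than $k$. It agrees with $y$ on $S\cup V$, and it determines $V$. ∎

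The second theorem uses $\mathbb F_q$-valued polynomials, as in [GR06].

**Theorem A.2.** *Let $b\ge1$, $w=b(q-1)$, and $n\ge c+w$. There are input lists $Y$ of size $q$ with*
$$|\Lambda(Y,\,k-1+q^{-b-c}N)|\ge q^{\binom{n-c}{w}}.$$

*Proof.* Let $\nu=n-c$, and choose linear coordinates on $V_0$. The multilinear forms of degree $w$ over $\mathbb F_q$ give $q^{\binom\nu w}$ distinct functions $V_0\to\mathbb F_q$. Each of them is a polynomial of total degree at most $w$ in the functions $x_i=X^{q^i}$, for $0\le i<\nu$.

On $V_0$, we have $x_i^q=x_{i+1}$ for $i<\nu-1$. Since $\Pi_{V_0}$ vanishes there, $x_{\nu-1}^q$ is a linear combination of $x_0,\dots,x_{\nu-1}$. Each of these substitutions lowers the total degree. Applying them repeatedly makes every exponent at most $q-1$. So each of our functions is represented by a polynomial $g(X)$ of degree at most
$$(q-1)(q^{\nu-1}+\dots+q^{\nu-b})=(1-q^{-b})|V_0|.$$

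Fix $S\subseteq U\setminus V_0$ of size $k-1-(1-q^{-b})|V_0|$. Let $Y_x=\Pi_S(x)\,\mathbb F_q$ for $x\in V_0$, and let $Y_x=\{0\}$ otherwise. The polynomials $\Pi_S\cdot g$ are distinct and have degree less than $k$. Each takes a value in $Y_x$ at all $k-1+q^{-b-c}N$ points of $S\cup V_0$. ∎

Taking $b=\lfloor\log_q(1/\varepsilon)\rfloor-c-1$ and $N$ large in these two theorems gives the last two parts of Theorem 1.4.
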